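\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\Plov}{\operatorname{Plov}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}

\title[The values of the polynomial log-volume growth]{The values of the polynomial log-volume growth on compact K\"ahler manifolds and in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

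\begin{document}

\begin{abstract}
Let $f$ be a zero entropy automorphism of a $d$-dimensional compact K\"ahler manifold, or of a $d$-dimensional projective variety in any characteristic. We attach to $f$ a partition $\lambda_1\ge\lambda_2\ge\cdots$ of $d$ such that $\Plov(f)=\sum\lambda_a^2$ and the first degree of $f^n$ grows like $n^{2\lambda_1-2}$. Every partition occurs on a power of an elliptic curve. This answers a question of Lin, Oguiso and Zhang, and replaces their bounds, and those of Hu and Jiang, by the exact list of values. We also find the list for each non-negative Kodaira dimension, and all finite GK-dimensions of twisted homogeneous coordinate rings of projective varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Zero entropy automorphisms}

Throughout, $X$ is either a compact K\"ahler manifold or a projective variety over an algebraically closed field of any characteristic, and $d=\dim X\ge1$. We write $N(X)$ for $H^{1,1}(X,\R)$ in the first case and for $N^1(X)_\R$ in the second. K\"ahler classes will also be called \emph{ample}.

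An automorphism $f$ of $X$ has \emph{zero entropy} if $f^*$ is quasi-unipotent on $N(X)$. Fix an ample class $H$ and put
$$H_t=(f^t)^*H,\qquad \Delta_n=H_0+H_1+\cdots+H_n .$$
The polynomial growth $k(f)$ and the polynomial log-volume growth $\Plov(f)$ are the integers determined by
$$\|(f^n)^*|_{N(X)}\|\asymp H_n\cdot H^{d-1}\asymp n^{k(f)},\qquad \Delta_n^d\asymp n^{\Plov(f)};$$
see \cite{Ke,CP,LOZ}. The number $k(f)$ is even and at most $2d-2$ \cite{DLOZ,HJ1}. Lin, Oguiso and Zhang compared the two invariants.

\begin{thm}[{\cite[Theorem 1.2]{LOZ}}]\label{LOZ}
Let $X$ be a compact K\"ahler manifold with $d\ge3$, and let $f$ have zero entropy and $k=k(f)>0$. Then
$$d+2k-2\le\Plov(f)\le k(d-1)+d-2 .$$
\end{thm}

They asked whether every value of $\Plov(f)$ is attained on a torus of the same dimension \cite[Question 1.5(2)]{LOZ}, and proved this for $d\le3$. For normal projective varieties, Hu and Jiang \cite{HJ1,HJ2} improved the bounds to
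\begin{equation}\label{HJ}
d+\frac{k(k+2)}4\le\Plov(f)\le\Big(\frac k2+1\Big)d .
\end{equation}
In \cite{HJ2} they answered the question for projective fourfolds. They also showed that, for $d\ge4$, either $\Plov(f)=d^2$ or $\Plov(f)\le d(d-2)+2\lfloor d/4\rfloor$.

\subsection{Polynomial log-volume growths}

Our main result answers the question affirmatively in every dimension, with no projectivity assumption.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold, or a projective variety over an algebraically closed field, of dimension $d$. Let $f$ be a zero entropy automorphism of $X$. There is a partition $\lambda(f)=(\lambda_1\ge\cdots\ge\lambda_\ell)$ of $d$ with the following properties.
\begin{enumerate}
\item We have
$$k(f)=2\lambda_1-2\qquad\text{and}\qquad\Plov(f)=\lambda_1^2+\cdots+\lambda_\ell^2 .$$
\item Let $b_1\ge\cdots\ge b_d$ list the numbers $0,2,\ldots,2\lambda_a-2$ for $a=1,\ldots,\ell$. Then
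$$\Delta_n^p\cdot H^{d-p}\asymp n^{p+b_1+\cdots+b_p}\qquad(0\le p\le d).$$
\item If $f^*$ fixes a nef class $\Lambda$ with $\Lambda^c\cdot H^{d-c}>0$, then $\ell\ge c$.
\end{enumerate}
Property (2) determines $\lambda(f)$. For any elliptic curve $E$, every partition of $d$ arises from an automorphism of $E^d$.
\end{thm}

\subsection{Optimal bounds}

The sharp form of Theorem~\ref{LOZ} is as follows.

\begin{cor}\label{bounds}
Put $r=k(f)/2+1$ and write $d=qr+s$ with $0\le s<r$. Then
$$r^2+d-r\le\Plov(f)\le qr^2+s^2 .$$
Both bounds are attained whenever $1\le r\le d$.
\end{cor}

The lower bound is that of \eqref{HJ}. The upper bound is smaller than that of \eqref{HJ} by $s(r-s)$. The first two dimensions not covered by \cite{LOZ,HJ2} give these values of $\Plov(f)$:
$$\begin{array}{c|cccccc}
k(f)&0&2&4&6&8&10\\ \hline
d=5&5&7,9&11,13&17&25&\\
d=6&6&8,10,12&12,14,18&18,20&26&36
\end{array}$$

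The Kodaira dimension can be prescribed as well. The next statement refines the bound $k(f)\le2(d-\kappa(X))$ of \cite[Theorem 1.1]{LOZ}.

\begin{cor}\label{kod}
Let $0\le\kappa\le d$. The pairs $(k(f),\Plov(f))$ of zero entropy automorphisms of compact K\"ahler $d$-folds of Kodaira dimension $\kappa$ are exactly the pairs $(2\lambda_1-2,\sum\lambda_a^2)$, where $\lambda$ is a partition of $d$ with at least $\kappa$ parts. For $\kappa\ge1$ the largest value of $\Plov(f)$ is $(d-\kappa+1)^2+\kappa-1$.
\end{cor}

\subsection{Gelfand--Kirillov dimension}

Let $X$ be projective and let $L$ be an ample line bundle. For $f$ of zero entropy, the twisted homogeneous coordinate ring $B(X,f,L)$ of \cite{AV} has GK-dimension $\Plov(f)+1$; see \cite{Ke} and \cite[Theorem 1.7]{LOZ}. Theorem~\ref{main} therefore gives the following.

\begin{cor}
Over any algebraically closed field, the GK-dimensions of these rings with $\dim X=d$ are exactly the numbers $1+\sum\lambda_a^2$, where $\lambda$ is a partition of $d$.
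\end{cor}

\subsection{Organization of the paper and remarks on the proof}

Section~\ref{s:exp} defines even integers $b_i$ satisfying the estimate in Theorem~\ref{main}(2). Their multiplicities were introduced by Hu and Jiang, who proved that each of $0,2,\ldots,k(f)$ occurs \cite[Theorem 3.2]{HJ1}. The associated products are quasi-nef sequences, as used in \cite{DLOZ,LOZ}. What we have to prove is that $b-2$ occurs at least as often as $b$. We do this in Section~\ref{s:key}, using the higher asymptotic cohomology of a class which is not nef.

For divisors, asymptotic cohomology was studied by K\"uronya \cite{Ku}, and Lemma~\ref{morse} is a weak form of the algebraic Morse inequalities of Demailly and Angelini \cite{An}. A K\"ahler manifold may have no divisors, so Sections~\ref{s:pot}--\ref{s:coh} construct a substitute for spaces of sections and for their cohomology. The idea that currents concentrated on very small sets can replace ample divisors is due to McCleerey \cite{Mc}, following Witt Nystr\"om \cite{WN}. The local approximation in Section~\ref{s:pot} follows the method of Duval and Sibony \cite{DS}, and the Koszul argument in Section~\ref{s:mod} is H\"ormander's \cite{Ho}. Section~\ref{s:end} gives the examples and completes the proofs.

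\subsection*{Notations and conventions}

Manifolds are connected, and varieties are irreducible and reduced. The growth rate of $\Delta_n^p\cdot H^{d-p}$ is unchanged if we change $H$ or replace $f$ by a positive power, because intersection numbers of nef classes are monotone. So we assume that $f^*$ is unipotent on $N(X)$, and we put $D=\log f^*$. Then
$$H_t=\sum_i\frac{t^i}{i!}D^iH .$$

Fix a countable dense $f^*$-stable $\Q$-subspace $V\subset N(X)$ containing $H$. In the projective case we take $H$ rational and $V=N^1(X)_\Q$. Let $V^+$ be the set of ample classes in $V$. We write $\alpha<\beta$ if $\beta-\alpha$ is ample. The letter $C$ denotes positive constants which may change from line to line.

\section{Exponents of invariant classes}\label{s:exp}

\subsection{Limits of complete intersections}

A product of $d-e$ classes defines a symmetric $e$-linear form on $N(X)$. Let $\cP_e$ be the closure of the set of forms $c\,\gamma_1\cdots\gamma_{d-e}$ with $c>0$ and all $\gamma_i$ ample. Multiplication by a nef class maps $\cP_e$ to $\cP_{e-1}$. A nonzero element of $\cP_e$ is positive on ample classes.

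By the Hodge index theorem (see \cite{DN} for the K\"ahler case), a form $S\in\cP_2$ has at most one positive eigenvalue. Let $A,B$ be ample. Decomposing $B$ and $H$ along $A$ and $A^\perp$, and applying Cauchy--Schwarz on $A^\perp$, we get
$$(SBH)(SA^2)\le2(SBA)(SAH).$$
Apply this to $S=\Theta A^{i-1}H^{e-i-1}$ for $1\le i<p$. For $\Theta\in\cP_e$ and $1\le p\le e$ we obtain
\begin{equation}\label{hodge}
(\Theta A^pH^{e-p})(\Theta BH^{e-1})\le2^{p-1}(\Theta BA^{p-1}H^{e-p})(\Theta AH^{e-1}).
\end{equation}
By continuity this holds for all nef $A$ and $B$.

Fix $0\ne\Theta\in\cP_e$ with $e\ge1$. Define a seminorm on $V$ by
$$\|\gamma\|=\inf\{\Theta GH^{e-1}: G\in V^+,\ -G<\gamma<G\}.$$
For $G\in V^+$ we have $\|G\|=\Theta GH^{e-1}$. If $\|\gamma\|=0$, then $\Theta\gamma=0$. Iterating \eqref{hodge} with $B=H$ and $A=\sum G_i/\|G_i\|$ gives
\begin{equation}\label{prod}
\Theta G_1\cdots G_e\le C\,\|G_1\|\cdots\|G_e\|\qquad(G_i\in V^+),
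\end{equation}
where $C$ depends only on $\Theta$ and $H$.

\subsection{The exponents}

Put $A_n=\Delta_n/n$. For large $n$ and all $i$ we have
\begin{equation}\label{dom}
-CA_n<n^iD^iH<CA_n .
\end{equation}
Indeed, take a linear form which is non-negative on the nef cone, and let $P(t)=\sum p_it^i$ be its value on $H_t$. Then $P\ge0$ on $\Z$. The equivalence of norms on polynomials of bounded degree gives $n^i|p_i|\le\frac Cn\sum_{t=0}^nP(t)$ for large $n$, uniformly in $P$. This proves \eqref{dom}.

Assume now that $\Theta$ is $f^*$-invariant. Let $b=b(\Theta)$ be the degree of the polynomial $t\mapsto\Theta H_tH^{e-1}$. It is even, since this polynomial is positive on $\Z$. We have $\|A_n\|\asymp n^b$, so \eqref{dom} shows that
\begin{equation}\label{null}
\|D^iH\|=0\qquad(i>b).
\end{equation}
Put $F=D^bH$. Modulo classes killed by $\Theta$, the class $F$ is the limit of the ample classes $b!\,t^{-b}H_t$. Hence $\Theta F$ is a nonzero invariant element of $\cP_{e-1}$.

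The \emph{exponents} of $\Theta$ are defined recursively by
$$b_1(\Theta)=b(\Theta),\qquad b_{i+1}(\Theta)=b_i(\Theta F).$$
They are even, and $b_1\ge\cdots\ge b_e\ge0$ by \eqref{null}.

\begin{lem}\label{growth}
For $0\le p\le e$ we have $\Theta A_n^pH^{e-p}\asymp n^{b_1+\cdots+b_p}$.
\end{lem}

\begin{proof}
By induction it suffices to show that $\Theta A_n^pH^{e-p}\asymp n^b\,\Theta FA_n^{p-1}H^{e-p}$ for $p\ge1$. The lower bound follows from \eqref{dom}. For the upper bound, apply \eqref{hodge} to $A=A_n$ and $B=t^{-b}H_t$, and let $t\to\infty$.
\end{proof}

The next four sections prove the following result.

\begin{thm}\label{key}
Let $0\ne\Theta\in\cP_e$ be $f^*$-invariant. Suppose that its largest exponent $b$ is positive and occurs exactly $m$ times. Then $b-2$ occurs at least $m$ times.
\end{thm}

\section{Potentials of K\"ahler forms}\label{s:pot}

In this section $(X,\omega)$ is a compact K\"ahler manifold. We normalize $d^c$ by $2\pi\,d^c\log|z|=d\arg z$.

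Let $\psi$ be a smooth function on $X$. A continuous function $w\ge\psi$ on $X$ is called \emph{$\psi$-flat} if it is smooth and satisfies $\omega+dd^cw=0$ on $\{w>\psi\}$. If $\psi$ is $\omega$-plurisubharmonic, then so is $w$, by the submean inequality.

\begin{pro}\label{deep}
For every $t>0$ there is a $(-t)$-flat function $w$ with $\max w=0$.
\end{pro}

We use two standard estimates.
\begin{itemize}
\item[(L1)] Let $\Omega\subset X$ be a Stein open set, and let $\Phi$ be smooth on $\Omega$ with $dd^c\Phi\ge c\omega$, where $c>0$. Let $l\ge l_0(X,\omega,c)$ and $q\ge1$. Then every $\dbar$-closed $(0,q)$-form $\eta$ in $L^2(\Omega,e^{-2l\Phi})$ equals $\dbar y$ for some $y$ with $\|y\|\le\|\eta\|$ \cite[Chapter VIII, \S6]{De}.
\item[(L2)] A smooth function $y$ on a ball of centre $z$ and radius $r$ in $\C^d$ satisfies
$$|y(z)|\le C\big(r^{-d}\|y\|_{L^2}+r\sup|\dbar y|\big).$$
\end{itemize}

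\begin{lem}\label{bump}
Let $B$ be a coordinate ball, and let $\chi\ge0$ be smooth with compact support in $B$. Suppose that
$$\omega+dd^c(\psi-a\chi)\ge\omega/2\qquad(0\le a\le d+1).$$
Let $w$ be $\psi$-flat, and let $z_0$ be a point with $w(z_0)>\psi(z_0)$. Then for every $\delta>0$ there is a $(\psi-\chi)$-flat function $w'$ with $w'(z_0)\ge w(z_0)-\delta$.
\end{lem}

\begin{proof}
Write $\omega=dd^c\varphi$ on $B$, and put $W=w+\varphi$, $\Psi=\psi+\varphi$ and $\rho=w-\psi$. Then $W$ is pluriharmonic on $B\cap\{\rho>0\}$. Fix $\ep>0$ with $10\ep<\min(\delta,\rho(z_0))$. Fix concentric balls
$$\supp\chi\subset B_1\Subset B_2\Subset\cdots\Subset B_5\Subset B.$$
Below, $l$ is a large integer, and constants do not depend on $l$.

\smallskip
\emph{Step 1: approximation.} Let $\ep'>0$ and $1\le j\le4$. Let $S_l$ be holomorphic on $B_{j+1}\cap\{\rho>\ep'\}$, with $\log|S_l|=lW+O(1)$. We claim that there is $s_l\in\mathcal O(B_{j+1})$ such that, on $B_j$,
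\begin{equation}\label{approx}
|s_l-S_l|\le e^{l(\Psi+4\ep')}\ \text{ if }\rho\ge3\ep',\qquad
|s_l|\le e^{l(\Psi+4\ep')}\ \text{ if }\rho\le3\ep'.
\end{equation}
Take a smooth function $0\le\kappa\le1$ equal to $0$ on $\{\rho\le2\ep'\}$ and to $1$ on $\{\rho\ge3\ep'\}$. By (L1) we can solve $\dbar y=S_l\dbar\kappa$ on $B_{j+1}$ with $\|ye^{-l\Psi}\|_{L^2}\le Ce^{3l\ep'}$. By (L2) with $r=1/l$, we have $|y|\le Cl^de^{l(\Psi+3\ep')}$ on $B_j$. So $s_l=\kappa S_l-y$ satisfies \eqref{approx}.

\smallskip
\emph{Step 2: periods.} Choose a compact polyhedron $Q$ with
$$\overline{B_3}\cap\{\rho\ge\ep\}\subset Q\subset B_4\cap\{\rho>0\}.$$
We claim that there are finitely many $g_i\in\mathcal O(B_4)$, with $|g_i|\le1$ and without zeros on $Q$, and real numbers $c_i$, such that
\begin{equation}\label{periods}
[d^cW]=\sum_i c_i\,[d^c\log|g_i|]\quad\text{in }H^1(Q,\R).
\end{equation}

The set $\Omega_0=B\cap\{\rho>0\}$ is Stein, because $-\log\rho$ is plurisubharmonic on it. So every class in $H^1(\Omega_0,\C)$ contains a closed holomorphic form. It follows that every real class is $[d^cp]$ for a pluriharmonic function $p$.

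Choose $\ep'>0$ with $\rho\ge5\ep'$ on $Q$. The set $\Omega_1=B_5\cap\{\rho>\ep'\}$ is relatively compact in $\Omega_0$, so $H_1(\Omega_1,\Z)$ has finitely generated image in $H_1(\Omega_0,\Q)$. Hence there are pluriharmonic functions $p_l$ on $\Omega_0$, lying in a bounded subset of a finite-dimensional space, such that $d^c(lW+p_l)$ has integral periods on $\Omega_1$. Write $lW+p_l=\log|S_l|$ on $\Omega_1$. Step 1 gives $s_l$ with $s_l/S_l\to1$ uniformly on $Q$. Thus $l^{-1}[d^c\log|s_l|]\to[d^cW]$ in $H^1(Q,\R)$. Linear subspaces of this finite-dimensional space are closed, so \eqref{periods} follows.

\smallskip
\emph{Step 3: approximate gluing.} Choose $a_i\in[1,2)$ with $a_i\equiv lc_i\bmod\Z$. By \eqref{periods} we can write
$$lW-\sum a_i\log|g_i|=\log|S|$$
with $S$ holomorphic on $B_3\cap\{\rho>\ep\}$. Let $s$ be given by Step 1 with $j=2$ and $\ep'=\ep$. On $B_2$ we have
\begin{equation}\label{sbound}
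|s|\le Ce^{l(\Psi+\max(\rho,4\ep))}.
\end{equation}
On $B_2\cap\{\rho>5\ep\}$ the function $L=\log(s/S)$ is holomorphic, and $|L|\le Ce^{l(4\ep-\rho)}$.

Let $\theta$ be a cut-off function with compact support in $B_2$ and equal to $1$ on $B_1$. On $O=B_1\cup\{\rho>5\ep\}$ define
$$\rho_1=\begin{cases}
\frac1l\big(\log|s|+\sum a_i\log|g_i|\big)-\Psi&\text{on }B_1,\\[2pt]
\rho+\frac1l\re(\theta L)&\text{on }\{\rho>5\ep\}.
\end{cases}$$
The two formulas agree on the overlap, and $\rho_1:O\to[-\infty,\infty)$ is continuous. Put
$$\Omega=\{z\in O:\rho_1+\chi>7\ep\}.$$
By \eqref{sbound} and the bound on $L$, we have $\rho_1<7\ep$ on $O\cap\{\rho\le6\ep\}$. Hence $\Omega$ lies in the compact subset $\supp\chi\cup\{\rho\ge6\ep\}$ of $O$.

By Cauchy's estimates for $L$, we have $dd^c\rho_1=-\omega-dd^c\psi+o(1)$ uniformly on $\Omega$. Therefore
\begin{equation}\label{psh}
-dd^c(\rho_1+a\chi)\ge\omega/3\quad\text{on }\Omega\qquad(0\le a\le d+1).
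\end{equation}
In particular $-\log(\rho_1+\chi-7\ep)$ is a strictly plurisubharmonic exhaustion, and $\Omega$ is Stein.

\smallskip
\emph{Step 4: exact correction.} The form $L\dbar\theta$, extended by zero, is $\dbar$-closed on $\Omega$, and $\chi$ vanishes on its support. By (L1) and \eqref{psh} there is a function $y$ on $\Omega$ with
$$\dbar y=L\dbar\theta,\qquad \big\|y\,e^{l(\rho_1+(d+1)\chi)}\big\|_{L^2(\Omega)}\le Ce^{4l\ep}.$$
The function $y$ is holomorphic on $\Omega\cap B_1$, and $\theta L-y$ is holomorphic on $\Omega\cap\{\rho>5\ep\}$. So $\rho_2=\rho_1-\frac1l\re y$ satisfies
$$\omega+dd^c(\psi+\rho_2)=0\quad\text{on }\Omega.$$

We show that $|y|\le1$ on the compact set $K=\{\rho_1+\chi\ge8\ep\}\subset\Omega$. Let $z\in K$ and $r=e^{-l(\chi(z)+\ep/d)}$. We first check that the ball of centre $z$ and radius $r$, taken in a fixed finite atlas, lies in $\Omega$.

If $\rho(z)\ge6\ep$, then $\rho_1=\rho+o(1)$ on this ball, and the uniform continuity of $\rho$ suffices. Otherwise $z\in\supp\chi$. Consider the functions $se^{-l(\Psi(z)+8\ep)}$ and $g_i$. By \eqref{sbound} they are bounded by $1$ on the ball of radius $1/l$ about $z$. Since $z\in K$ and $a_i\ge1$, each of them has modulus at least $e^{-l\chi(z)}$ at $z$. By the Schwarz lemma, each modulus changes by a factor of at most $2$ on the ball of radius $r$. Thus $\rho_1+\chi$ changes by $O(1/l)$ there, and the ball lies in $\Omega$.

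On this ball we have $\rho_1+(d+1)\chi\ge7\ep+d\chi(z)-O(r)$. So (L2) gives
$$|y(z)|\le Ce^{l(d\chi(z)+\ep)}\,e^{-l(7\ep+d\chi(z))}\,e^{4l\ep}+Ce^{-l\ep}\le1 .$$

Finally put
$$w'=\begin{cases}\psi-\chi+\max(\rho_2+\chi-9\ep,0)&\text{on }K,\\ \psi-\chi&\text{on }X\setminus K.\end{cases}$$
On $\partial K$ we have $\rho_2+\chi\le8\ep+1/l<9\ep$. Hence $w'$ is continuous and $(\psi-\chi)$-flat. Moreover $z_0\in K$ and $w'(z_0)\ge w(z_0)-10\ep$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{deep}]
Let $\varphi$ be a local potential of $\omega$ with a strict minimum $0$ at a point $z_0$. For small $\delta_0>0$, the function $\max(\delta_0-\varphi,0)$ extends by zero to a $0$-flat function which is positive at $z_0$.

Let $\chi_1,\ldots,\chi_J$ be a partition of unity subordinate to coordinate balls. Choose $c>0$ such that $\omega-c\sum a_j\,dd^c\chi_j\ge\omega/2$ whenever $0\le a_j\le d+1$. Applying Lemma~\ref{bump} to $c\chi_1,\ldots,c\chi_J$ in turn lowers a constant $\psi$ by $c$. We can keep $w(z_0)>0$ at each step.

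The constant $c$ does not depend on $w$, so we may repeat this $n\ge t/c$ times. We obtain a $(-nc)$-flat function $w$ with $\max w>0$. Then $\max(w-\max w,-t)$ has the required properties.
\end{proof}

\section{Section modules}\label{s:mod}

\subsection{Definition and the projective case}

\begin{defn}\label{def}
A \emph{section module} consists of the following data.
\begin{itemize}
\item[(R0)] An abelian category in which all short exact sequences split, with an additive function $\dim$ from isomorphism classes to $\R_{\ge0}$.
\item[(R1)] Objects $R_\alpha$, for $\alpha\in V^+$, with $\dim R_\alpha=\alpha^d/d!$.
\item[(R2)] A countable set of \emph{variables} $x$ with degrees $\deg x\in V^+$, infinitely many of each degree. For $t\in\Q_{>0}$ there are morphisms $x^t:R_\alpha\to R_{\alpha+t\deg x}$. They commute with one another, and $x^sx^t=x^{s+t}$.
\end{itemize}
A \emph{system} is a finite sequence of powers of distinct variables, and $\deg x^t=t\deg x$. We require:
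\begin{itemize}
\item[(R3)] For each $\alpha\in V^+$ and each system $(y_0,\ldots,y_d)$, the Koszul complex
$$0\to R_\alpha\to\bigoplus_iR_{\alpha+\deg y_i}\to\cdots\to R_{\alpha+\sum\deg y_i}\to0$$
is exact.
\end{itemize}
\end{defn}

\begin{pro}\label{exist}
A section module exists.
\end{pro}

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers $\nu$.

\begin{proof}[Proof when $X$ is projective]
Put $l=l_\nu=\nu!$. Take as objects the sequences of vector spaces $E_\nu$ of dimension $O(l^d)$, with $\dim E=\lim_{\mathcal U}l^{-d}\dim E_\nu$. Take as morphisms the sequences of linear maps, ignoring finitely many terms.

Lift a basis of $V$ to line bundles. Then $l\alpha$ is a line bundle for large $\nu$, and we put $R_\alpha=(H^0(X,l\alpha))_\nu$. For each variable $x$ in turn, choose a section $g_x$ of a very ample multiple $n_x\deg x$, such that any $j\le d+1$ of the divisors chosen so far meet properly. Let $x^t$ act as $g_x^{tl/n_x}$. Then (R1) is asymptotic Riemann--Roch, and (R3) follows from Serre vanishing.
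\end{proof}

\subsection{A category of Hilbert spaces}\label{ss:cat}

Let $l=l_\nu\to\infty$ be a sequence of integers, to be chosen later. Let $T=(T_\nu)$ be a sequence of bounded operators between Hilbert spaces. For $c\in\R$, let $P_\nu(c)$ be the spectral subspace of $|T_\nu|$ for the interval $(e^{cl},\infty)$, and put
$$n_T(c)=\lim_{\mathcal U}l^{-d}\dim P_\nu(c),\qquad \rk T=\sup_cn_T(c).$$
Call $T$ \emph{tame} if $n_T(c)\to0$ as $c\to+\infty$, and \emph{null} if $\rk T=0$. The min-max principle gives
$$n_{ST}(c+c')\le n_S(c)+n_T(c'),\qquad n_{S+T}(c+1)\le n_S(c)+n_T(c).$$
So the sequences of Hilbert spaces form an additive category $\mathsf H$, whose morphisms are tame sequences modulo null ones. In this category $\rk(ST)\le\min(\rk S,\rk T)$. Put $\dim E=\rk(\mathrm{id}_E)$, and call $E$ \emph{finite} if $\dim E<\infty$. An object of dimension $0$ is a zero object.

Let $T$ be a morphism of finite rank. By a diagonal argument, choose $c_\nu\to-\infty$ along $\mathcal U$ so slowly that $P=(P_\nu(c_\nu))_\nu$ has dimension $\rk T$. Then $T$ is null on $P^\perp$. The inverse $T'$ of $T:P\to TP$ is tame, since $n_{T'}(c)\le\rk T-n_T(-c)$. Thus $T$ is a projection onto a direct summand, followed by an isomorphism and by the inclusion of a direct summand.

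It follows that the finite objects satisfy (R0). It also follows that a morphism of finite rank has an image, which is finite and is functorial in commutative squares.

\subsection{The K\"ahler case}

We need the leading term of the Bergman kernel expansion; see \cite{Ti}, and \cite{HM} for open manifolds, where the required spectral gap is given by (L1).
\begin{itemize}
\item[(L3)] Let $\Omega$ and $\Phi$ be as in (L1). Let $(s_i)$ be an orthonormal basis of the holomorphic functions in $L^2(\Omega,e^{-2l\Phi}\omega^d)$. Then, locally uniformly on $\Omega$,
$$l^{-d}\sum_i|s_i|^2e^{-2l\Phi}\omega^d\longrightarrow(dd^c\Phi)^d/d!\qquad(l\to\infty).$$
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{exist} when $X$ is K\"ahler]
Enumerate $V^+$ and the variables. At stage $\nu$ we consider only the first $\nu$ of each. Each object and morphism below is defined for all large $\nu$, which is enough. The integer $l=l_\nu$ is chosen last, so large that the finitely many estimates of stage $\nu$ hold.

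\smallskip
\emph{Step 1: weights.} Choose K\"ahler forms $\omega_a$ whose classes form a basis of $N(X)$, and put $\omega=\sum\omega_a$. Apply Proposition~\ref{deep} to each $\omega_a$ with $t=\nu+1$, obtaining functions $w_a$. The sets
$$U=\bigcap_a\{w_a>-\nu\}\ \Subset\ U'=\bigcap_a\{w_a>-\nu-1\}$$
are Stein. Put $v=-\nu^{-1/2}\sum w_a\ge0$. Then $dd^cv=\nu^{-1/2}\omega$ on $U'$. For $\nu\ge4$ the sets
$$K_0=\{v\le1\}\ \subset\ K_1=\{v\le\sqrt\nu/2\}$$
are compact in $U$. The $w_a$ are $\omega_a$-plurisubharmonic with maximum $0$, so they are bounded in $L^1(X)$ independently of $\nu$. Hence the volume of $X\setminus K_0$ tends to $0$ as $\nu\to\infty$.

For $\alpha=\sum\alpha_a[\omega_a]\in V^+$, fix a smooth function $u_\alpha$, independent of $\nu$, such that $\theta_\alpha=\sum\alpha_a\omega_a+dd^cu_\alpha$ is a K\"ahler form. Put
$$\Phi_\alpha=u_\alpha-\sum\alpha_aw_a.$$
Then $dd^c\Phi_\alpha=\theta_\alpha$ on $U'$. For given $\alpha,\gamma,t$, the function $\Phi_{\alpha+t\gamma}-\Phi_\alpha-t\Phi_\gamma$ is bounded independently of $\nu$.

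For $\tau=0,1,2$, let $E^\tau_\alpha$ be the object of $\mathsf H$ given by the Bergman spaces of $U$ with norms
$$\|s\|_\tau^2=\int_U|s|^2e^{-2l(\Phi_\alpha-\tau v)}\omega^d .$$
For large $\nu$ we have $\theta_\alpha/2\le dd^c(\Phi_\alpha-\tau v)\le\theta_\alpha$ on $U'$.

\smallskip
\emph{Step 2: dimensions.} We claim that the identity maps $E^2_\alpha\to E^1_\alpha$ and $E^1_\alpha\to E^0_\alpha$, and their composite, all have rank $\alpha^d/d!$.

For the upper bound, fix $c>0$ and $\tau\in\{0,1\}$. Let $P$ be a subspace on which $\|s\|_\tau\ge e^{-cl}\|s\|_{\tau+1}$. For large $\nu$ we have $v\ge c+1$ outside $K_1$. So for $s\in P$, the set $U\setminus K_1$ contributes at most $e^{-2l}\|s\|_\tau^2$ to $\|s\|_\tau^2$. Summing over an orthonormal family in $P$ and using (L3) on $K_1$, we get $l^{-d}\dim P\le\alpha^d/d!+o(1)$.

For the lower bound, let $0\le\mathsf T\le1$ be the operator on the Bergman space with $\tau=2$ whose quadratic form is the contribution of $K_0$ to $\|s\|_2^2$. By (L3), for $l$ large in terms of $\nu$,
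$$l^{-d}\operatorname{tr}\mathsf T=\frac1{d!}\int_{K_0}(\theta_\alpha-2\nu^{-1/2}\omega)^d+o(1)=\frac{\alpha^d}{d!}+o(1).$$
Cover $K_0$ by finitely many balls whose doubles are relatively compact in $U$. A unit vector which vanishes to order $i$ at all their centres is at most $2^{-i}e^{C_\nu l}$ on $K_0$, by the Schwarz lemma. So the $j$-th eigenvalue of $\mathsf T$ is at most $\exp(C_\nu l-j^{1/d}/C_\nu)$. Hence, for large $l$, the eigenvalues below $e^{-2l}$ have sum at most $1$. The remaining eigenvectors span a space of dimension at least $\operatorname{tr}\mathsf T-1$. On this space $\|s\|_0\ge e^{-3l}\|s\|_2$, because $v\le1$ on $K_0$. This proves the claim.

Let $R_\alpha$ be the image of $E^1_\alpha\to E^0_\alpha$, and let $R'_\alpha$ be the image of $E^2_\alpha\to E^1_\alpha$. Then (R1) holds. By the claim, the composite
\begin{equation}\label{retract}
R'_\alpha\to E^1_\alpha\to R_\alpha
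\end{equation}
is an isomorphism.

\smallskip
\emph{Step 3: variables.} Write $\Phi_x=\Phi_{\deg x}$. We construct an integer $n=n_\nu$ and functions $g_x\in\mathcal O(U')$ such that, on $\overline U$,
\begin{equation}\label{gx}
|g_x|e^{-n\Phi_x}\le e^n,\qquad \max_{0\le i\le d}|g_{x_i}|e^{-n\Phi_{x_i}}>e^{-n}
\end{equation}
for all $x$ and all distinct $x_0,\ldots,x_d$.

By (L3) on $U'$ and compactness, there are an integer $n_0$ and finitely many $s_{x,j}\in\mathcal O(U')$ such that $\mu_x=\max_j|s_{x,j}|$ satisfies $1\le\mu_xe^{-n_0\Phi_x}\le e^{n_0/2}$ on $\overline U$. For a large integer $a$, put
$$n=an_0,\qquad g_x=\sum_jc_{x,j}s_{x,j}^a,$$
where the $c_{x,j}$ are independent and uniformly distributed in the unit disc. The first inequality in \eqref{gx} is clear.

The function $|g_x|/\mu_x^a$ is Lipschitz on $\overline U$ with constant $C_\nu a$. At a given point, it is at most $\delta$ with probability at most $\delta^2$. Take $\delta=a^{-d-1}$ and a net in $\overline U$ of mesh $\delta/(2C_\nu a)$. The probability that some $d+1$ of these functions are at most $\delta$ at a common point of the net is $O\big((a/\delta)^{2d}\delta^{2d+2}\big)=O(a^{-2})$. So for some choice of coefficients, the maximum of any $d+1$ of them is at least $\delta/2$ on $\overline U$. This gives the second inequality.

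Take $l$ divisible by $\nu!\,n$, and let $x^t$ act by multiplication by $g_x^{tl/n}$. As a map $E^\tau_\alpha\to E^\tau_{\alpha+t\deg x}$, it has norm at most $e^{Cl}$, with $C$ independent of $\nu$. These maps commute with those of Step 2. So they act on $R$ and $R'$, and (R2) holds.

\smallskip
\emph{Step 4: exactness.} Let $y_i=x_i^{t_i}$ for $0\le i\le d$ be a system. For $I\subset\{0,\ldots,d\}$, consider the weight $\Phi_\alpha-v+\sum_{i\in I}t_i\Phi_{x_i}$. Let $\mathcal L^{I,q}$ be the domain of $\dbar$ in the corresponding $L^2$ space of $(0,q)$-forms on $U$, with its graph norm. The operator $\dbar$ and the Koszul differential make $\mathcal L$ a double complex in $\mathsf H$.

By (L1), for each $I$ the augmented complex
$$0\to E^1_{\alpha+\sum_{i\in I}\deg y_i}\to\mathcal L^{I,0}\to\cdots\to\mathcal L^{I,d}\to0$$
is contractible in $\mathsf H$. For each $q$, the Koszul complex $\mathcal L^{\bullet,q}$ is contractible too. Indeed, by \eqref{gx} there is a smooth partition of unity $(\pi_i)$ near $\overline U$, independent of $l$, subordinate to the sets $\{|g_{x_i}|e^{-n\Phi_{x_i}}>e^{-n}\}$. Contraction with $(\pi_ig_{x_i}^{-t_il/n})_i$ is a homotopy of norm at most $C_\nu e^{Cl}$, and we may assume that $C_\nu\le e^l$.

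By the usual double complex argument, the Koszul complex of the $E^1$ becomes exact after applying $\operatorname{Hom}_{\mathsf H}(A,-)$, for every object $A$. By \eqref{retract}, the Koszul complex of $R$ is a retract of it. This proves (R3).
\end{proof}

\section{Cohomology of section modules}\label{s:coh}

\subsection{Definition and vanishing}

Fix a section module $R$. Let $\beta\in V$, and let $\sigma$ be a system of length $j\ge0$, with degrees $\alpha_1,\ldots,\alpha_j$. Choose a system $y=(y_0,\ldots,y_d)$ with $\beta+\deg y_a>\sum\alpha_i$ for all $a$. Consider the objects
$$R_{\beta-\sum_{i\in I}\alpha_i+\sum_{a\in J}\deg y_a}\qquad\big(I\subset\{1,\ldots,j\},\ \emptyset\ne J\subset\{0,\ldots,d\}\big),$$
placed in degree $|J|-1-|I|$. The Koszul differentials of $\sigma$ and $y$ make them a complex. Let $H^q(\beta;\sigma)$ be its cohomology, and put
$$h^q=\dim H^q,\qquad h^{\ge q}=\sum_{i\ge q}h^i.$$
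We omit $\sigma$ when it is empty. In the projective case, $h^q(\beta;\sigma)$ measures the cohomology of $l\beta$ on an intersection of divisors of classes $l\alpha_i$.

The result does not depend on $y$. Indeed, given a second choice $y'$, form the complex with three indices $I$, $J\ne\emptyset$ and $J'\ne\emptyset$. By (R3), both complexes map quasi-isomorphically to it.

Suppose that $(s,\sigma)$ is a system and $\deg s=\gamma$. Its complex is the cone of $s$. So we have a long exact sequence
\begin{equation}\label{les}
\cdots\to H^q(\beta-\gamma;\sigma)\to H^q(\beta;\sigma)\to H^q(\beta;s,\sigma)\to H^{q+1}(\beta-\gamma;\sigma)\to\cdots.
\end{equation}
Comparing the cones of two maps with the cone of their composite gives
\begin{equation}\label{sub}
h^q(\beta;x^{a+b},\sigma)\le h^q(\beta;x^a,\sigma)+h^q(\beta-a\deg x;x^b,\sigma).
\end{equation}
Differences of order $d+1$ kill polynomials of degree $d$, so (R1) gives, for $j\le d$,
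\begin{equation}\label{euler}
\sum_q(-1)^qh^q(\beta;\sigma)=\frac1{(d-j)!}\int_{[0,1]^j}\alpha_1\cdots\alpha_j\Big(\beta-\sum t_i\alpha_i\Big)^{d-j}dt .
\end{equation}

\begin{lem}\label{van}
We have $h^q(\beta;\sigma)=0$ in each of the following cases:
\begin{enumerate}
\item $q>d$ or $j>d$;
\item $q>0$ and $\beta>\sum\alpha_i$;
\item $q<d-j$ and $\beta<0$;
\item $q<0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) There are no terms in degree greater than $d$. If $j>d$, the Koszul complex of $\sigma$ is exact for each fixed $J$, by (R3).

(2) By (R3), the complex is quasi-isomorphic to the Koszul complex of $\sigma$ alone, which lies in degrees $\le0$.

(3) By \eqref{les} we may assume that $j=0$. Write $\beta=-\alpha$. Take distinct variables $x_0,\ldots,x_d$ of degree $\alpha$ and a large integer $N$. Put
$$z_i=x_i^{1/N},\qquad M_n=R_{(n+d+1)\alpha/N}\quad(n\ge0),\qquad r=\alpha^d/N^d.$$
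Then $\dim M_n=r(n+d+1)^d/d!$. By (R3), $M_n$ is the sum of the images $\mu M_0$, where $\mu$ runs over the monomials of degree $n$ in $S=\Z[z_0,\ldots,z_d]$.

Order the monomials of each degree lexicographically. Let $K_\mu\subset M_0$ be the preimage under $\mu$ of $\sum_{\mu'<\mu}\mu'M_0$. Then $K_\mu\subset K_{\mu_0}$ if $\mu$ divides $\mu_0$, and
$$\dim M_n=\sum_{\deg\mu=n}\dim(M_0/K_\mu).$$
For any fixed $\mu_0$, all but $O(n^{d-1})$ monomials of degree $n$ are multiples of $\mu_0$. Letting $n\to\infty$, we get $\dim(M_0/K_{\mu_0})\ge r$.

Choose $\mu_0$ divisible by all monomials of degree at most $2(d+1)N$, and let $P$ be a complement of $K_{\mu_0}$ in $M_0$. For $n\le2(d+1)N$, the map $P\otimes S_n\to M_n$ is a monomorphism, because each $P\to M_0/K_\mu$ is. Its cokernel has dimension at most
$$r\left(\frac{(n+d+1)^d}{d!}-\binom{n+d}d\right)=O(1/N).$$

Now compute $H^q(-\alpha)$ with $y_i=z_i^{2N}$. The objects $P\otimes S_{(2|J|-1)N-d-1}$ form a subcomplex, and the quotient has total dimension $O(1/N)$. This subcomplex is $P$ tensored with a graded piece of the Koszul complex of $z_0^{2N},\ldots,z_d^{2N}$ on $S$; the term with $J=\emptyset$ in that piece is zero. So it is exact in degrees $q<d$. Hence $h^q(-\alpha)=O(1/N)$ for $q<d$, and we let $N\to\infty$.

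(4) Use descending induction on $j$, starting from (1). For $j\le d$, choose a new variable $s$ of degree $\gamma>\beta$. By \eqref{les} and (3),
$$h^q(\beta;\sigma)\le h^q(\beta-\gamma;\sigma)+h^q(\beta;s,\sigma)=0.\qedhere$$
\end{proof}

\subsection{Two estimates}

\begin{lem}\label{morse}
We have $h^q(\beta;\sigma)=0$ for $q>d-j$. Moreover:
\begin{enumerate}
\item If $G\in V^+$ and $\beta+G>\sum\alpha_i$, then for $0\le q\le d-j$,
$$h^q(\beta;\sigma)\le\alpha_1\cdots\alpha_j\,G^q\,(\beta+(q+1)G)^{d-j-q}.$$
\item If $B\in V^+$ and $j\le d$, then $h^{d-j}(-B;\sigma)\ge\alpha_1\cdots\alpha_jB^{d-j}/(d-j)!$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be as in (1), and let $s$ be a new variable of degree $G$. By \eqref{les} and Lemma~\ref{van}(4), we have $h^0(\beta;\sigma)\le h^0(\beta+G;\sigma)$. By Lemma~\ref{van}(2) and (4), the right side is an Euler characteristic. So \eqref{euler} gives (1) for $q=0$.

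For $q\ge1$, \eqref{les} and Lemma~\ref{van}(2) give
$$h^q(\beta;\sigma)\le h^{q-1}(\beta+G;s,\sigma).$$
The right side satisfies the hypothesis of (1) with the same $G$. Induction on $q$ proves (1). Together with Lemma~\ref{van}(1), it also proves the vanishing. Statement (2) now follows from Lemma~\ref{van}(3) and \eqref{euler}.
\end{proof}

\begin{lem}\label{compare}
Let $m\ge1$ and $N=d^d$. Let $(s,s_1,\ldots,s_r,\sigma)$ be a system such that $\alpha=\deg s$ and $A=\sum\deg s_i$ satisfy $\alpha<A$. Let $\Gamma$ be the finite set of sums $\sum n_i\deg s_i$ with integers $0\le n_i\le N$. Then
$$h^{\ge m}(\beta+NA+\alpha;s,\sigma)\le C_d\Big(h^{\ge m}(\beta;\sigma)+\sum_i\max_{\gamma\in\Gamma}h^{\ge m}(\beta+\gamma;s_i,\sigma)\Big),$$
where $C_d$ depends only on $d$.
\end{lem}

\begin{proof}
Put $u^q(\gamma)=h^{\ge q}(\beta+\gamma;\sigma)$. Let $\eta\in V^+$, and take new variables $x_1,\ldots,x_{d+1}$ of degree $\eta$. Repeated use of \eqref{les}, with Lemma~\ref{van}(1), gives
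\begin{equation}\label{koszul}
u^q(\gamma+\eta)\le\sum_{a=0}^dh^{\ge q}(\beta+\gamma;x_1,\ldots,x_a,\sigma)\le2^{d+1}\sum_{i=0}^du^{q+i}(\gamma-i\eta).
\end{equation}
Put $\alpha'=A-\alpha\in V^+$. For integers $n$ and $a\ge1$, put
$$v^q(n,a)=\max\big(u^q(nA+a\alpha),\,u^q(nA+a\alpha')\big).$$
We have $nA-ia\alpha=(n-ia)A+ia\alpha'$, and the same holds with $\alpha$ and $\alpha'$ exchanged. So \eqref{koszul} gives
$$v^q(n,a)\le2^{d+1}\Big(u^q(nA)+\sum_{i=1}^dv^{q+1}(n-ia,ia)\Big).$$
Start from $v^m(N,1)$ and iterate until we reach $v^{d+1}=0$. In the terms $u^q(nA)$ which appear, $n\ge N-(d+\cdots+d^{d-1})\ge0$. Together with \eqref{les}, this gives
$$h^{\ge m}(\beta+NA+\alpha;s,\sigma)\le u^m(NA+\alpha)+u^m(NA)\le C\sum_{n=0}^Nu^m(nA).$$
Finally, pass from $0$ to $nA$ by adding one $\deg s_i$ at a time. By \eqref{les},
$$u^m(nA)\le u^m(0)+n\sum_i\max_{\gamma\in\Gamma}h^{\ge m}(\beta+\gamma;s_i,\sigma).\qedhere$$
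\end{proof}

\section{Multiplicities of the exponents: proof of Theorem~\ref{key}}\label{s:key}

Let $\Theta$, $e$, $b$ and $m$ be as in Theorem~\ref{key}. Let $\|\cdot\|$ be the seminorm attached to $\Theta$.

\subsection{Cohomology along $\Theta$}

For a section module and a system $\sigma$, put
$$h_\Theta(\beta;\sigma)=\limsup\ c\,h^{\ge m}(\beta;\zeta,\sigma).$$
Here $c>0$, and $\zeta$ is a system with degrees $\gamma_1,\ldots,\gamma_{d-e}$. The upper limit is taken as all $\gamma_i\to0$, as $c\,\gamma_1\cdots\gamma_{d-e}\to\Theta$, and as the variables of $\zeta$ leave every finite set. Inequality \eqref{sub} and Lemma~\ref{compare} remain valid for $h_\Theta$.

Suppose that $\sigma$ has degrees $\alpha_1,\ldots,\alpha_j$, with $j<e$. Then
\begin{equation}\label{lip}
|h_\Theta(\beta+\gamma;\sigma)-h_\Theta(\beta;\sigma)|\le C\,\|\gamma\|\prod_i\|\alpha_i\|\ \Big(\|\beta\|+\|\gamma\|+\sum_i\|\alpha_i\|\Big)^{e-j-1},
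\end{equation}
where $C$ depends only on $\Theta$ and $H$. To see this, first let $\gamma\in V^+$, and let $s$ be a new variable of degree $\gamma$. By \eqref{les}, the difference before passing to the limit is at most $c\,h^{\ge m-1}(\beta+\gamma;s,\zeta,\sigma)$. Apply Lemma~\ref{morse}(1) with $G=G_0+\gamma+\sum\alpha_i$, where $-G_0<\beta<G_0$, and then apply \eqref{prod}. For general $\gamma$, write $\gamma=(\gamma+G_1)-G_1$ with $-G_1<\gamma<G_1$.

For $0\le j\le e-m$ and $\alpha_i\in V^+$, define
$$\phi_j(\beta;\alpha_1,\ldots,\alpha_j)=\sup\ \limsup_{\ep_1,\ldots,\ep_j\to0}\frac{h_\Theta(\beta;x_1^{\ep_1},\ldots,x_j^{\ep_j})}{\ep_1\cdots\ep_j}.$$
The supremum is over all section modules and all distinct variables with $\deg x_i=\alpha_i$. By Proposition~\ref{exist} it is taken over a non-empty set. The function $\phi_j$ is symmetric in the $\alpha_i$.

Call a function $\phi:(V^+)^j\to\R_{\ge0}$ \emph{quasi-linear} if there is a constant $C$ such that, in each argument,
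$$\alpha<\sum t_i\alpha'_i\quad\Longrightarrow\quad\phi(\ldots,\alpha,\ldots)\le C\sum t_i\,\phi(\ldots,\alpha'_i,\ldots)$$
for all finite families $t_i\in\Q_{>0}$ and $\alpha'_i\in V^+$.

\begin{pro}\label{phi}
Put $p=e-j$. Let $\boldsymbol\alpha$ denote both $(\alpha_1,\ldots,\alpha_j)$ and the product $\alpha_1\cdots\alpha_j$.
\begin{enumerate}
\item We have $\phi_j(f^*\beta;f^*\boldsymbol\alpha)=\phi_j(\beta;\boldsymbol\alpha)$.
\item If $G$ and $\beta+G$ lie in $V^+$, then
$$\phi_j(\beta;\boldsymbol\alpha)\le\sum_{q=m}^p\Theta\,\boldsymbol\alpha\,G^q(\beta+(q+1)G)^{p-q}.$$
\item If $p=m$, $B\in V^+$ and $\gamma\in V$, then
$$\phi_j(-B+\gamma;H,\ldots,H)\ge\frac{\Theta B^mH^j}{m!}-C\|\gamma\|(\|B\|+\|\gamma\|)^{m-1}.$$
\item If $j\ge1$ and $\phi_{j-1}(\beta;\cdot)$ vanishes identically, then $\phi_j(\beta;\cdot)$ is quasi-linear.
\end{enumerate}
\end{pro}

\begin{proof}
The map $f^*$ preserves $V^+$, the intersection form and $\Theta$. So regrading a section module by $f^*$ gives another one, and (1) follows. Statements (2) and (3) follow from Lemma~\ref{morse} and \eqref{lip}.

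For (4), let $\alpha_1<\sum t_i\alpha'_i$. Fix a section module and distinct variables $x_1,\ldots,x_j$ of degrees $\alpha_1,\ldots,\alpha_j$. Choose new variables $x'_i$ of degrees $\alpha'_i$. For small positive rational $\ep_1,\ldots,\ep_j$ and an integer $n\ge1$, put
$$\pi=\ep_1\cdots\ep_j,\qquad\ep=\max\ep_i,\qquad\sigma_n=(x_2^{\ep_2/n},\ldots,x_j^{\ep_j/n}).$$
By \eqref{sub} and \eqref{lip},
$$h_\Theta(\beta;x_1^{\ep_1},\sigma_1)\le n^{j-1}h_\Theta(\beta;x_1^{\ep_1},\sigma_n)+O(\pi\ep).$$
By Lemma~\ref{compare} and \eqref{lip},
$$h_\Theta(\beta;x_1^{\ep_1},\sigma_n)\le C_d\,h_\Theta(\beta;\sigma_n)+C_d\sum_ih_\Theta\big(\beta;(x'_i)^{t_i\ep_1},\sigma_n\big)+O(\pi\ep\,n^{1-j}).$$
The implied constants do not depend on $n$ or on the $\ep_i$. By hypothesis, $n^{j-1}h_\Theta(\beta;\sigma_n)\to0$ as $n\to\infty$. Combine the two inequalities and divide by $\pi$. Let $n\to\infty$, and then let $\ep\to0$. Taking the supremum, we obtain quasi-linearity with constant $C_d$.
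\end{proof}

\subsection{A lemma on unipotent orbits}

\begin{lem}\label{orbit}
If $\phi:(V^+)^j\to\R_{\ge0}$ is quasi-linear and not identically zero, then $\inf_{t\in\Z}\phi(H_t,\ldots,H_t)>0$.
\end{lem}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. For $\mathbf a\in(V^+)^{j-1}$, define a seminorm on $V$ by
$$|\gamma|_{\mathbf a}=\inf\Big\{\sum t_i\,\phi(\alpha_i,\mathbf a):\ -\sum t_i\alpha_i<\gamma<\sum t_i\alpha_i\Big\},$$
where $t_i\in\Q_{>0}$ and $\alpha_i\in V^+$. For $\alpha\in V^+$ we have
$$|\alpha|_{\mathbf a}\le\phi(\alpha,\mathbf a)\le C|\alpha|_{\mathbf a}.$$
Every ample class is smaller than a multiple of $H$, so $|H|_{\mathbf a}\ne0$ for some $\mathbf a$. Let $r$ be the largest integer such that $|D^rH|_{\mathbf a}\ne0$ for some $\mathbf a$. Put
$$\phi'(\mathbf a)=\limsup_{t\to\infty}\ r!\,t^{-r}\phi(H_t,\mathbf a).$$
Then $|D^rH|_{\mathbf a}\le\phi'(\mathbf a)\le C|D^rH|_{\mathbf a}$. So $\phi'$ is finite, quasi-linear and not identically zero.

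The class $(f^*-1)^rH_t$ differs from $D^rH$ by a combination of the $D^iH$ with $i>r$. Choose an integer $C'$ with $-C'H<(f^*-1)^rH<C'H$, and apply $(f^t)^*$. We get
$$|D^rH|_{\mathbf a}=|(f^*-1)^rH_t|_{\mathbf a}\le C'\phi(H_t,\mathbf a).$$
Hence $\phi'(\mathbf a)\le CC'\phi(H_t,\mathbf a)$ for all $t$ and $\mathbf a$. The induction hypothesis for $\phi'$ finishes the proof.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Put $F=D^bH$, $M=D^{b-1}H$ and $M_t=(f^t)^*M$. By the definition of $m$, we have $m\le e$ and $\Theta F^mH^{e-m}>0$. For integers $t\ne0$, put
$$B_t=\frac{(b-1)!}{|bt|^{b-1}}H_{bt}\in V^+.$$
Modulo classes of seminorm zero, \eqref{null} gives $M_t=M+tF$. Since $b$ is even, it also gives $\operatorname{sgn}(t)B_t=M+tF+O(1/|t|)$. Hence, as $|t|\to\infty$,
\begin{equation}\label{Bt}
\|M_t-\operatorname{sgn}(t)B_t\|=O(|t|^{-1}),\qquad\|B_t\|=O(|t|),\qquad\Theta B_t^mH^{e-m}\asymp|t|^m .
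\end{equation}

First let $t\to-\infty$. In Proposition~\ref{phi}(3), take $B=B_t$ and $\gamma=M_t+B_t$. The main term has order $|t|^m$, and the error is $O(|t|^{m-2})$. So $\phi_{e-m}(M_t;H,\ldots,H)>0$ for some $t$. By Proposition~\ref{phi}(1), $\phi_{e-m}(M;\cdot)$ is not identically zero.

Let $j\ge0$ be minimal such that $\phi_j(M;\cdot)$ is not identically zero, and put $p=e-j$. By Proposition~\ref{phi}(1), (4) and Lemma~\ref{orbit}, there is $c>0$ such that
\begin{equation}\label{lower}
\phi_j(M_t;H,\ldots,H)=\phi_j(M;H_{-t},\ldots,H_{-t})\ge c\qquad(t\in\Z).
\end{equation}

Next let $t\to+\infty$. By \eqref{Bt} there is $G_t\in V^+$ with $M_t+G_t>B_t$ and $\|G_t\|=O(1/t)$. Proposition~\ref{phi}(2), \eqref{prod} and \eqref{lower} give
$$c\le C\sum_{q=m}^pt^{-q}\,t^{p-q}=O(t^{p-2m}).$$
Therefore $p\ge2m$.

Finally, by \eqref{dom}, the class $G=Cn^{1-b}A_n$ satisfies $-G<M<G$ for large $n$. Apply Proposition~\ref{phi}(2) to $M$ and $G$. With \eqref{lower} for $t=0$ and Lemma~\ref{growth}, we get
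$$c\le Cn^{p(1-b)}\,\Theta A_n^pH^{e-p}\le Cn^{\sum_{i\le p}(b_i-b+1)} .$$
So $\sum_{i\le p}(b_i-b+1)\ge0$. The first $m$ terms of this sum equal $1$. The other $p-m\ge m$ terms are at most $-1$, because the exponents are even. This forces $p=2m$ and $b_{m+1}=\cdots=b_{2m}=b-2$.
\end{proof}

\section{Examples and proofs of Theorem~\ref{main} and its corollaries}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{main}(1) and (2)]
Let $b_1\ge\cdots\ge b_d$ be the exponents of the intersection form $[X]\in\cP_d$. Then $b_1=k(f)$; write $b_1=2g$. Let $m_i$ be the multiplicity of $2i$ among the exponents, and put $F_i=D^{2i}H$. Define
$$\Theta_g=[X],\qquad\Theta_{i-1}=\Theta_iF_i^{m_i}\quad(0\le i\le g).$$
The exponents of $\Theta_i$ are those exponents of $[X]$ which are at most $2i$. Applying Theorem~\ref{key} to $\Theta_g,\ldots,\Theta_1$ in turn, we get
$$1\le m_g\le m_{g-1}\le\cdots\le m_0,\qquad\sum m_i=d .$$

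Let $\lambda(f)$ be the conjugate of this partition, so that $m_i=\#\{a:\lambda_a>i\}$. Then $\lambda_1=g+1$ and $\ell=m_0$, and the $b_i$ are the numbers listed in (2). So (2) is Lemma~\ref{growth}. For $p=d$ it gives
$$\Plov(f)=\sum_a\big(1+3+\cdots+(2\lambda_a-1)\big)=\sum_a\lambda_a^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Let $\nu_i$ be the largest $c$ with $\Theta_i\Lambda^c\ne0$; in particular $\nu_{-1}=0$. We claim that
\begin{equation}\label{exch}
\Theta_iF_i^a\Lambda^c\ne0\quad\Longrightarrow\quad a+c\le m_i+\nu_{i-1}.
\end{equation}
We may assume that $p=a+c>m_i$. Modulo classes killed by $\Theta_i$, the class $F_i$ is a limit of ample classes. So it may be treated as nef in products with $\Theta_i$. Put $A=F_i+\Lambda$. Then $\Theta_iA^p\ne0$.

Apply \eqref{hodge} with $B=F_i$ to $\Theta_iF_i^u$, for $u=0,\ldots,m_i-1$ in turn. It shows that $\Theta_iF_i^{u+1}A^{p-u-1}\ne0$. Since $\Theta_{i-1}F_i=0$, we conclude that $\Theta_{i-1}\Lambda^{p-m_i}\ne0$. This proves \eqref{exch}.

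For $0\le i<g$, consider the invariant form $\Theta=\Theta_{i+1}\Lambda^{\nu_i}$. We have $\Theta F_{i+1}^{m_{i+1}}=\Theta_i\Lambda^{\nu_i}\ne0$, and one more factor $F_{i+1}$ kills this form. So the largest exponent of $\Theta$ is $2i+2$, with multiplicity $m_{i+1}$. By \eqref{exch}, the exponent $2i$ has multiplicity at most $m_i+\nu_{i-1}-\nu_i$. Theorem~\ref{key} gives
$$m_{i+1}+\nu_i\le m_i+\nu_{i-1}.$$
Also $\nu_g\le m_g+\nu_{g-1}$ by \eqref{exch}. Chaining these inequalities, we get $\nu_g\le m_0=\ell$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
The following examples are those of \cite[\S6]{LOZ} and \cite{Hu}. Let $J_n$ be the automorphism of $E^n$ given by a unipotent Jordan block. For the product polarization $H$, the number $(J_n^t)^*H\cdot H^{n-1}$ is proportional to the sum of the squares of the entries of $J_n^t$. So $k(J_n)=2n-2$, and hence $\lambda(J_n)=(n)$.

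Expanding $\Delta_n^p\cdot H^{d-p}$ on a product shows that the list of exponents of a product automorphism is the union of the lists of its factors. So $J_{\lambda_1}\times\cdots\times J_{\lambda_\ell}$ has partition $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bounds}]
Moving a unit from one part to another part which is at least as large increases the sum of squares. So, among the partitions of $d$ with largest part $r$, the minimum is attained at $(r,1,\ldots,1)$ and the maximum at $(r,\ldots,r,s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kod}]
For $\kappa=0$ this is Theorem~\ref{main}. Let $\kappa=\kappa(X)\ge1$, and choose a pluricanonical map whose image has dimension $\kappa$. The automorphism $f$ acts linearly on the target projective space. Take an equivariant K\"ahler desingularization of the graph of this map. On it, the pullback $\Lambda$ of the hyperplane class is nef and invariant, and $\Lambda^\kappa\ne0$. Passing to this model changes neither $k(f)$ nor $\Plov(f)$ \cite[Propositions 2.5 and 2.11]{LOZ}. By Theorem~\ref{main}(3), the partition of the lifted automorphism has at least $\kappa$ parts.

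Conversely, let $\lambda$ have at least $\kappa$ parts. Choose a curve $Y$ of genus at least $2$ with a surjection $\pi:Y\to E$. As in \cite[\S7]{LOZ}, the automorphism $J_n$ lifts to the finite cover $Y\times E^{n-1}$ of $E^n$, by
$$(y,z_2,\ldots,z_n)\mapsto(y,\ z_2+\pi(y),\ z_3+z_2,\ \ldots,\ z_n+z_{n-1}).$$
Make this replacement in $\kappa$ of the factors of $J_{\lambda_1}\times\cdots\times J_{\lambda_\ell}$. The resulting manifold has Kodaira dimension $\kappa$. Both invariants are unchanged, by the same two propositions of \cite{LOZ}.

Among the partitions of $d$ with at least $\kappa\ge1$ parts, the largest sum of squares is attained at $(d-\kappa+1,1,\ldots,1)$. This gives the last assertion.
\end{proof}

\end{document}
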